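# Global Existence, Uniform-in-Time Inviscid Limit and Lamb's Damping Law for the Free Surface Navier–Stokes Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional free surface Navier–Stokes equations with gravity, in infinite depth and without surface tension. We prove that small, localized, nearly irrotational waves generate global solutions, under a smallness condition on the wave that does not depend on the viscosity $\nu$. As $\nu\to0$, the surface and the velocity converge to the inviscid water wave in $L^\infty$, uniformly on the whole time axis. In the energy norm the solution stays for all time within $O(\nu^{1/2})$ of the inviscid wave damped by $e^{2\nu t\Delta}$. This justifies Lamb's damping law for the nonlinear problem. It also shows that the inviscid limit holds in the energy norm exactly for times $o(1/\nu)$.

## 1 Introduction

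A viscous incompressible fluid of infinite depth, with gravity normalized to one, is governed by

$$
\begin{cases}
u_t+u\cdot\nabla u+\nabla \pi=\nu\Delta u,\qquad \nabla\cdot u=0, & x\in\Omega_t,\\
h_t=u\cdot\mathbf N,\qquad \pi\mathbf n-2\nu Su\,\mathbf n=h\mathbf n, & x\in\Sigma_t .
\end{cases}\tag{1.1}
$$

Here $x=(y,z)\in\mathbb R^2\times\mathbb R$, $\Omega_t=\{z<h(t,y)\}$, $\Sigma_t=\partial\Omega_t$, $\mathbf N=(-\nabla h,1)$, $\mathbf n=\mathbf N/|\mathbf N|$, and $Su$ is the symmetric gradient. The data must satisfy the compatibility condition $\Pi Su_0\mathbf n=0$ on the surface, where $\Pi=I-\mathbf n\otimes\mathbf n$.

For $\nu=0$ and $u=\nabla\phi$, let $\psi$ be the trace of $\phi$, $\Lambda=|\nabla_y|$ and $U=h+i\Lambda^{1/2}\psi$. With $G(h)$ the Dirichlet–Neumann operator, (1.1) becomes the water wave equation

$$
\mathcal LU=\mathcal N(U),\qquad \mathcal L=\partial_t+i\Lambda^{1/2},\tag{1.2}
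$$

$$
\mathcal N(U)=(G(h)-\Lambda)\psi+\frac i2\Lambda^{1/2}\Big[\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{1+|\nabla h|^2}-|\nabla\psi|^2\Big].
$$

We ask for how long, and in what sense, (1.2) describes a slightly viscous fluid.

### 1.1 Survey of Previous Results

For fixed viscosity, local solutions go back to Beale [B1]. Small global solutions were constructed by Beale [B2] and Guo and Tice [GT] in finite depth, and by Saito and Shibata [SaS] in infinite depth with surface tension. These results rely on dissipation, and the admissible size of the data depends on $\nu$.

For (1.2), small global solutions were constructed by Germain, Masmoudi and Shatah [GMS] and by S. Wu [W], using dispersion. Ginsberg and Pusateri [GP] treated inviscid flows with a small vorticity vanishing on the surface, up to times almost inverse to its size.

Masmoudi and Rousset [MR] proved the inviscid limit of (1.1) on a finite time interval independent of $\nu$. Wang and Xin [WX] and Elgindi and Lee [EL] included surface tension. F. Wu [FW] studied the vorticity layer and the convergence rates, again on a fixed finite interval. That paper is the starting point of the present one.

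Lamb [La, §§348–349] computed from the linearized equations that a wave of wavenumber $k$ decays like $e^{-2\nu k^2t}$. Nonlinear models with this damping were derived formally by Dias, Dyachenko and Zakharov [DDZ], and related models are analysed in [GS].

In the whole space, global results uniform in the viscosity are known for viscoelasticity [CLLM] and for the Navier–Stokes–Poisson system, by Rousset and Sun [RS]. We know of no such result for (1.1).

### 1.2 Formulation of the Problem and Motivations

For a solution of (1.1) we use the orthogonal decomposition

$$
u=\nabla\phi+w,\qquad \Delta\phi=0,\qquad \nabla\cdot w=0,\qquad w\cdot\mathbf n|_{\Sigma_t}=0,
$$

and define $\psi$ and $U$ as above. We write $f^\flat(y,z)=f(y,z+h)$, a function on $\mathbb R^3_-$. Data are prescribed at $t=2$, as in [GMS]. Put

$$
\|U\|_X=\sup_{t\ge2}\Big(t|U|_{W^{4,\infty}}+t^{-\delta}|U|_{H^{N_0}}+t^{-\delta}\big|y\,e^{it\Lambda^{1/2}}U\big|_{L^2}+|U|_{L^2}\Big).
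$$

The main theorem of [GMS] gives the following.

*If $\delta>0$ is small and $N_0\ge C/\delta$, every sufficiently small datum in $W^{6,1}\cap H^{N_0}\cap L^2(|y|^2dy)$ generates a unique global solution $U^E$ of (1.2), and $\|U^E\|_X$ is bounded by a constant times the norm of the datum.*

Lamb's dispersion relation is

$$
(\mu+2\nu k^2)^2+k=4\nu^2k^3\sqrt{k^2+\mu/\nu}.\tag{1.3}
$$

By the implicit function theorem it has a root $\mu(k)$ such that $\mu/\sqrt k$ is an analytic function of $\nu^{1/2}k^{3/4}$ near $0$, and

$$
d(k):=\mu(k)+i\sqrt k=-2\nu k^2+\sqrt2(1+i)\nu^{3/2}k^{11/4}+O(\nu^2k^{7/2}).
$$

Fix a smooth cutoff $\chi_0$ equal to $1$ on $[0,1]$ and supported in $[0,2]$. The damping operator is

$$
\Theta(t)=\chi_0(\nu^{1/4}\Lambda)\,e^{td(\Lambda)} .
$$

A potential flow violates the compatibility condition in general, so we allow an initial vorticity layer. We take $h_0=h^E(2)$ and $u_0=\nabla\phi^E(2)+w_0$, where $\nabla\cdot w_0=0$, $\Pi Su_0\mathbf n=0$ on the surface, and

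$$
|\partial_z^j\partial_y^\alpha w_0^\flat|\le\big(\nu^{\frac{1-j}2}e^{z/\sqrt\nu}+\nu\langle z\rangle^{-2}\big)g(y)\quad(j+|\alpha|\le N+1),\qquad |g|_{L^2}+|g|_{L^\infty}\le a.\tag{1.4}
$$

We assume $U^E(2),w_0^\flat\in H^\infty$, with no bound on the higher norms.

The difficulty is that the vorticity does not tend to zero with $\nu$. It is of order $a$ in a layer that thickens like $\sqrt{\nu t}$ and fills the region of the wave when $t\sim1/\nu$. Meanwhile the wave stretches this vorticity at a rate $a/t$, which is not integrable.

### 1.3 Main Results

Strong solutions are defined in Appendix B.

**Theorem 1.1.** *There are integers $N,N_0$ and constants $a,\nu_0,C>0$ such that the following holds with $\delta=1/N$. Let $U^E$ solve (1.2) with $\|U^E\|_X\le a$, let $0<\nu\le\nu_0$, and let the data be as above. Then (1.1) has a unique global strong solution. For all $t\ge2$ it satisfies:*

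*(1) Lamb's law:*

$$
|U-\Theta U^E|_{L^2}+\|w\|_{L^2(\Omega_t)}\le C\nu^{7/10},\qquad |U-e^{2\nu t\Delta}U^E|_{L^2}\le C\nu^{1/2}.
$$

*(2) The inviscid limit, each velocity being flattened with its own surface:*

$$
|h-h^E|_{W^{1,\infty}}\le C\nu^{7/10},\qquad \|u^\flat-(\nabla\phi^E)^\flat\|_{L^\infty}\le C\nu^{3/8}.
$$

*(3) Decay, uniformly in $\nu$:*

$$
\|u\|_{L^\infty}\le Ct^{-1/4},\qquad |\nabla h|_{L^\infty}\le Ct^{-1/2},\qquad \Big(\frac1t\int_t^{2t}|\nabla h|_{L^\infty}^2\Big)^{1/2}\le \frac Ct .
$$

**Corollary 1.2.** *Fix $U^E\ne0$ as in Theorem 1.1, and let $f_\infty=\lim_{t\to\infty}e^{it\Lambda^{1/2}}U^E$ be its scattering state. For every $\tau>0$,*

$$
\lim_{\nu\to0}\Big(\int_{\Omega_t}|u|^2+\int h^2\Big)\Big|_{t=\tau/\nu}=|e^{2\tau\Delta}f_\infty|_{L^2}^2 .
$$

*Moreover, $\sup_{t\le T_\nu}|U-U^E|_{L^2}\to0$ if and only if $\nu T_\nu\to0$.*

**Remark 1.3.** (i) Admissible data exist for every $\nu$ whenever $\|U^E\|_X\le a/C$. Define

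$$
\mathbf t=-2|\mathbf N|^{-1}\Pi\nabla^2\phi^E\mathbf n\big|_{\Sigma_2},\qquad F=\tfrac12z^2e^{2z/\sqrt\nu}(\mathbf t_1,\mathbf t_2),
$$

and $w_0^\flat=(\partial_zF,\ \partial_zF\cdot\nabla h_0-\nabla_y\cdot F)$. Then $w_0$ is divergence free and $\nabla w_0=\mathbf N\otimes\mathbf t$ on the surface, which gives the compatibility condition.

(ii) The exponent $1/2$ in (1) is optimal. This follows from the first estimate in (1) at $t=1/\nu$ and the $\nu^{3/2}$ term in $d$. We have not optimized the other exponents.

The proof uses the Lagrangian coordinates of the damped wave $\Theta U^E$, with particles labelled at $t=\infty$. In these coordinates the wave neither transports nor stretches the rotational part. That part then solves a perturbed Navier–Stokes system in a half-space, and we bound it in scale-critical norms of Kato type [K] without any loss.

The remaining estimates may lose small powers of $\nu$ and $t$. The top-order energy is even allowed to grow polynomially. The error in the wave is about $\nu^{3/4}$ in $L^2$, too large for dissipation alone to control. We control it by Strichartz estimates on time windows whose length is the damping time of each frequency.

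Following the wave displacement is the idea of Lagrangian mean theory [AM], and it plays the role of the vorticity normal form in [GP]. The good unknown is due to Alinhac [A]. Its use for (1.1), and the use of the tangential stress to control normal derivatives, come from [MR]. We also use Lannes's linearization [L] and the quadratic normal form of [S, GMS].

Section 2 sets up the coordinates and the bootstrap. Sections 3 and 4 estimate normal and tangential derivatives. Sections 5 and 6 treat the vorticity layer and the wave, and Section 7 concludes. The appendices contain the derivation of the equations and the local theory.

## 2 The Damped Wave, Its Coordinates and the Bootstrap Assumptions

### 2.1 Notation

We choose, in this order, a large $p$, a large $N\ge100p$, a small $\epsilon$ and a small $\nu_0$. We set

$$
N_0=8pN,\quad a=\epsilon^2,\quad \gamma=\frac1{4p},\quad \frac1q=\frac12-\frac1p,\quad \frac1r=\frac12-\frac1N,\quad \ell=\sqrt{\nu t},\quad \ell_1=\min(\ell,1).
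$$

Constants in $\lesssim$ may depend on $p,N$, but not on $\epsilon,\nu,t$. We write $f\lessapprox g$ if $f\lesssim\nu^{-C_0/p}t^{C_0/N}g$ with an **absolute** constant $C_0$. For functions of time,

$$
\operatorname{Av}_sf(t)=\Big(\frac1t\int_{I_t}|f|^s\Big)^{1/s},\qquad I_t=[t/2,t]\cap[2,\infty).
$$

We write $f\preceq_sg$ for $\operatorname{Av}_sf\lesssim g$, and $\preceq$ for $\preceq_r$.

The derivatives $\partial^\alpha$ are horizontal, $\nabla$ is the full gradient, and a subscript $h$ marks horizontal components. The $P_\lambda$ are horizontal Littlewood–Paley projections. Single bars denote norms on $\mathbb R^2$, taken at $z=0$ unless stated otherwise. We use

$$
|f|_s=|f|_{L^s},\qquad |U|_{k,s}=|\Lambda^{1/3}U|_{W^{k,s}},\qquad \|f\|_{s',s;k}=\sum_{|\alpha|\le k}\|\partial^\alpha f\|_{L^{s'}_zL^s_y}.
$$

We omit $k=0$, and abbreviate $\|f\|_k=\|f\|_{2,2;k}$ and $\|f\|=\|f\|_0$.

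We use freely the following standard facts.

- The inequality $\|f\|_{\infty,s}^2\lesssim\|f\|_{2,s}\|\partial_zf\|_{2,s}$.
- Korn's inequality $\|\nabla f\|\lesssim\|Sf\|$ in the half-space and its small Lipschitz perturbations.
- The Marcinkiewicz multiplier theorem in mixed-norm Lebesgue spaces with exponents in $(1,\infty)$ [Li].

By the last fact and reflection, the Leray projection $\mathbb P$ of $\mathbb R^3_-$ and the operator $\mathbb Q=\nabla\Delta_{\rm Dir}^{-1}\operatorname{div}$ are bounded in these spaces. Also $\nabla\mathbb Pf$ is bounded by $\nabla f$, and the heat equation has maximal regularity.

The energy identity for (1.1) gives

$$
\|u\|_{L^2}^2+|U|_2^2+\nu\int_2^t\|\nabla u\|_{L^2}^2\lesssim1.\tag{2.1}
$$

### 2.2 Potential Flows and the Damped Wave

Given $U$, let $\phi$ be the harmonic extension of $\psi$ below the graph of $h$. Define

$$
\Gamma(U)=(\nabla\phi)^\flat,\qquad \mathbf b(U)=\big(\Gamma_h,\ \mathbf N\cdot\Gamma-\mathbf N\cdot\Gamma|_{z=0}\big).
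$$

The field $\mathbf b$ is divergence free and tangent to $\{z=0\}$. Let $\pi_p$ be the corresponding pressure: $\pi_p+\frac12|\nabla\phi|^2$ is harmonic, and $\pi_p=h$ on the surface.

**Lemma 2.1.** *Let $k\le2N$ and $s\in[2,p]$. Let $F$ be one of the following maps, measured together with all its derivatives of order at most $k$:*

- *$\Gamma$, $\mathbf b$ or $\nabla\pi_p^\flat$ in $L^\infty_zL^s_y$;*
- *$\nabla\Gamma$ or $\nabla\pi_p^\flat$ in $L^2_zL^s_y$;*
- *$\mathcal N$ in $L^s$.*

*For small $U$ we have $F(U)=\sum_nF_n(U,\dots,U)$, with $F_n$ symmetric and real multilinear, and*

$$
\|F_n(U_1,\dots,U_n)\|\le C^n\prod_i|U_i|_{k+8,s_i}\qquad\text{if } s_i\in[2,p],\quad \sum_i\frac1{s_i}\ge\frac1s .
$$

*Proof.* Laplace's equation reads $\operatorname{div}(\mathsf E\nabla\phi^\flat)=0$, where $\mathsf E-I$ is a polynomial in $\nabla h$ without constant term. Hence

$$
\nabla\phi^\flat=\nabla e^{z\Lambda}\psi-\mathbb Q\big((\mathsf E-I)\nabla\phi^\flat\big),
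$$

and we expand in a Neumann series. The factors $\nabla h$ do not depend on $z$, and

$$
\|\nabla e^{z\Lambda}\psi\|_{8,s;k}\lesssim\sum_\lambda\lambda^{3/8}\langle\lambda\rangle^k|P_\lambda U|_s\lesssim|U|_{k+1,s}.
$$

By Sobolev embedding we may raise the $s_i$ until Hölder's relation holds. We raise first those of the factors $\nabla h$, so that $\mathbb Q$ acts only with exponents in $[2,p^2]$. Normal derivatives follow from the equation, and they give the $L^\infty_z$ bounds.

The components of $\nabla\phi$, and $\pi_p+\frac12|\nabla\phi|^2$, are the harmonic extensions of their traces. The same series and the bound $\|\nabla e^{z\Lambda}f\|_{2,s;k}\lesssim|f|_{k+1,s}$ therefore give the $L^2_z$ estimates. Finally, $\mathcal N$ is expressed by $\nabla h$, $\nabla\psi$, $\Lambda\psi$ and $\Gamma|_{z=0}$. ∎

The kernel of $P_\lambda e^{-it\Lambda^{1/2}}$ is $O(\lambda^{3/2}/t)$. The weighted norm bounds $e^{it\Lambda^{1/2}}U^E$ in $L^s$ for $1<s\le2$. Interpolating with the $H^{N_0}$ bound, we get

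$$
|P_\lambda U^E|_p\lesssim\epsilon^2t^{-1+3/p}\lambda^{5/4}\langle\lambda\rangle^{-3N}.\tag{2.2}
$$

The kernels of $P_\lambda\Theta$ and $P_\lambda(1-\Theta)$ have $L^1$ norms $\lesssim e^{-c\nu t\lambda^2}$ and $\lesssim\min(1,\nu t\langle\lambda\rangle^4)$ respectively. Put

$$
U^a=\Theta U^E,\qquad \mathcal N^E=\mathcal N(U^E),\qquad \varrho_a=t^{-1+6/p}\langle\ell\rangle^{-1/2}\le\nu^{-7/p}t^{-1-1/p}.
$$

Then $\partial_tU^a=\mu(\Lambda)U^a+\Theta\mathcal N^E$, and

$$
|U^a|_{W^{2N,p}}\lesssim\epsilon^2t^{-1+3/p}\langle\ell\rangle^{-1},\qquad |\Theta\mathcal N^E|_{W^{2N,p}}\lesssim\epsilon^2\varrho_a/t.\tag{2.3}
$$

For the second bound, note that each quadratic term of $\mathcal N$ is $\nabla$, $\Lambda$ or $\Lambda^{1/2}$ applied to a product; see (6.4). The $W^{4,\infty}$ decay gives a bound without loss:

$$
\sum_\lambda(\lambda^{1/2}+\lambda^3)|P_\lambda U^a|_\infty\lesssim\epsilon^2\min(1/t,\varrho_a).\tag{2.4}
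$$

### 2.3 The Coordinates

**Lemma 2.2.** *There are volume-preserving diffeomorphisms $Y(t)$ of the closed half-space such that $\partial_tY=\mathbf b(U^a)\circ Y$ and*

$$
\|\nabla^j(Y-x,\partial_tY)\|_{\infty,p}\lesssim\epsilon^2\varrho_a,\qquad \|\nabla^j\partial_tY\|_{\infty,2}\lesssim t\qquad(j\le N+5).
$$

*Proof.* Let $\mathbf b_1$ be the linear part of $\mathbf b$. Put

$$
\xi=\mathbf b_1(\mu(\Lambda)^{-1}U^a),\qquad R=\mathbf b(U^a)-\partial_t\xi-\mathbf b(U^a)\cdot\nabla\xi.
$$

The operator $\mathbf b_1\mu^{-1}$ has order zero, and the linear terms cancel in $R$. By (2.3), $\xi$ and $R$ have sizes $\epsilon^2\varrho_a$ and $\epsilon^2\varrho_a/t$ in $L^\infty_zL^p_y$, with $N+10$ derivatives. Their vertical components vanish at $z=0$. We solve

$$
Y(t)=x+\xi(t,Y(t))-\int_t^\infty R(t',Y(t'))\,dt'
$$

by contraction. Differentiating in $t$ gives the flow equation. The Jacobian is constant in time and tends to $1$.

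Differentiating in $x$ gives the bounds. Here composition with $Y$ is bounded on mixed-norm spaces at the cost of one derivative. Indeed, $y\mapsto Y_h$ is a diffeomorphism close to the identity for each $z$, and

$$
|f\circ Y|\lesssim\int_{|z'-z|\le1,\ z'<0}(|f|+|\partial_zf|)(Y_h,z')\,dz'.\qquad∎
$$

We parametrize $\Omega_t$ by the volume-preserving map

$$
\Phi=Y+\eta e_3,\qquad \eta=h\circ Y_h .
$$

Let $A=(\nabla\Phi)^{-1}$, with rows $A^k$. Put $\partial_i^\Phi=A^k_i\partial_k$ and $\mathsf G=\nabla\Phi^T\nabla\Phi$. Then $\partial_kA^k=0$. On $z=0$ we have $A^3=J\,\mathbf N\circ Y_h$, where $J=\det\nabla_yY_h$.

Write $v=u\circ\Phi=v_p+w$, with $v_p=\Gamma(U)\circ Y$. We keep the letters $w,\pi,\pi_p$ for their compositions with $\Phi$. The material derivative is $D_t=\partial_t+b\cdot\nabla$, where

$$
b=A(v-\partial_t\Phi)=W+b',\qquad W=Aw,\qquad b'=(\nabla Y)^{-1}\big(\mathbf b(U)-\mathbf b(U^a)\big)\circ Y .
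$$

Both $W$ and $b'$ are divergence free and tangent to the boundary. The main wave has disappeared from $b$. Our unknown for the rotational part is

$$
m=\mathbb P(\nabla\Phi^Tv)=\mathbb P(\mathsf GW),\qquad\text{so that}\qquad W=m-\mathbb P((\mathsf G-I)W).\tag{2.5}
$$

### 2.4 The Bootstrap Assumptions

Let $\hat U=U-U^a$ and $\hat\varrho=|\hat U|_{50,p}$. Define

$$
\|m\|_{(1)}=\|m\|_{2,p;30},\quad \|m\|_{(2)}=\|\nabla m\|_{2,p;30},\quad \|m\|_{(3)}=\|\nabla_ym\|_{\infty,p;29}+\|\nabla\nabla_ym\|_{2,p;29}.
$$

In Sections 3–6 the solution is the one given by Lemma B.1, and we assume on $[2,T]$ that

$$
|\hat U|_2\le\nu^{7/10},\qquad \hat\varrho\le\nu^{7/10}t^{-\gamma}\langle\ell\rangle^{-1},\qquad \operatorname{Av}_r\hat\varrho\le\nu^{1/5}\ell_1t^{-1-\gamma},\tag{H1}
$$

$$
\|m\|_{(1)}\le\epsilon\nu\ell^{-1/2},\qquad \operatorname{Av}_r\|m\|_{(2)}\le\epsilon\nu\ell^{-3/2},\qquad \operatorname{Av}_r\|m\|_{(3)}\le\epsilon\nu\ell^{-2}=\epsilon/t,\tag{H2}
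$$

$$
\|\nabla v\|_{2,p}\le1.\tag{H3}
$$

Put $\varrho=\epsilon^2\varrho_a+\hat\varrho$. Then

$$
\varrho\lesssim\epsilon^2t^{-1/2},\qquad \varrho\preceq\epsilon^2t^{-1+6/p},\qquad \varrho\preceq\nu^{-7/p}t^{-1-\gamma}.\tag{2.6}
$$

We write $f=O(\varrho)$ if all derivatives of $f$ of order at most $35$ are $\lesssim\varrho$ in $L^\infty_zL^p_y$. By Lemmas 2.1 and 2.2, the quantities $\nabla\Phi-I$, $\partial_t\Phi$ and $v_p$ are $O(\varrho)$, and $b'=O(\hat\varrho)$. The fields $\nabla v_p$ and $\nabla\pi_p$ obey the same bound in $L^2_zL^p_y$.

By (2.5), $\|(1,\nabla)(W-m)\|_{(1)}\lesssim\varrho\|(1,\nabla)m\|_{(1)}$. So $W$, $\mathsf GW$ and $w$ satisfy (H2) up to a constant. Interpolating in $z$, frequency by frequency for the second estimate, we obtain

$$
\|(W,w)\|_{\infty,p;30}\preceq_{2r}\epsilon\sqrt{\nu/t},\qquad \|w\|_{\infty,p;12}\lesssim\nu^{3/8}t^{-1/8}\|\nabla w\|_{2,p}^{1/2}.\tag{2.7}
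$$

In particular $\|v\|_{\infty,\infty;10}\lesssim\epsilon$, by (H3).

## 3 Estimates for Normal Derivatives

In this section we bound low-order normal derivatives. We then collect in one function all the coefficients needed for the energy estimates.

Let $\varpi=2\nu\,\mathbf n\cdot Su\,\mathbf n$, pulled back to $z=0$. By incompressibility it involves only $\nabla\Phi$ and $\nabla_yv$. The function $\pi'=\pi-\pi_p$ equals $\varpi$ on the boundary and solves

$$
\Delta^\Phi\pi'=-\nabla^\Phi\cdot\big(w\cdot\nabla^\Phi(2v_p+w)\big).
$$

Since $\Delta^\Phi=\operatorname{div}(\mathsf G^{-1}\nabla)$, the boundedness of $\mathbb Q$ gives, for $s=2,p$,

$$
\begin{aligned}
\|\nabla\pi'\|_{2,s;6}&\lesssim\|w\|_{\infty,\infty;6}\|\nabla(v_p,w)\|_{2,s;6}+\nu\|\nabla_yv\|_{\infty,s;7},\\
\|\nabla^2\pi'\|_{2,s;5}&\lesssim\|\nabla\pi'\|_{2,s;6}+\epsilon\|\nabla w\|_{2,s;5}.
\end{aligned}\tag{3.1}
$$

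The second line uses the following observation. For a divergence-free field $f$,

$$
A^3\cdot\partial_zf=-\sum_{j\le2}A^j\cdot\partial_jf.\tag{3.2}
$$

Hence every term of the matrix square $(\nabla^\Phi f)^2$ contains a factor $\nabla_yf$.

**Lemma 3.1.** *Let $s\in\{2,p\}$ and $\mathcal T_s=\|\nabla v\|_{2,s;8}+|U|_{20,s}$. Then*

$$
\begin{aligned}
&\|\nabla v(t)\|^2_{2,s;5}+\int_2^te^{t'-t}\big(\nu\|\nabla^2v\|_{2,s;5}^2+\nu^2\|\nabla^3v\|_{2,s;4}^2\big)dt'\\
&\qquad\lesssim\epsilon^2e^{-t}+\|\nabla_yv(t)\|^2_{2,s;5}+\int_2^te^{t'-t}\mathcal T_s^2\,dt' .
\end{aligned}
$$

*For $s=2$ the right side also bounds $\nu\|\nabla^2v(t)\|^2$.*

*Proof.* Put $\sigma_j=\partial_j\Phi\cdot S^\Phi v\,A^3$ for $j=1,2$. Then $\sigma=0$ on the boundary. By (3.2), $\nabla v$ is a linear combination of $\sigma$ and $\nabla_yv$, with coefficients smooth in $\nabla\Phi$. We have

$$
(D_t-\nu\Delta^\Phi)\nabla^\Phi v=-(\nabla^\Phi v)^2-(\nabla^\Phi)^2\pi.
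$$

Together with (3.1) and Lemma 2.1, this gives, in the norm $\|\cdot\|_*=\|\cdot\|_{2,s;5}$,

$$
\|(\partial_t-\nu\Delta)\sigma\|_*\lesssim\mathcal T_s+\|b\|_{\infty,\infty;5}\|\nabla\sigma\|_*+\epsilon\nu\|(\nabla,\nabla^2)\sigma\|_* .
$$

For fixed $\nu$, parabolic regularity for this Dirichlet problem makes the norms below finite.

Apply maximal regularity for $\partial_t+1-\nu\Delta$ to $\sigma^\sharp(t')=e^{(t'-t)/2}\sigma(t')$ on $[2,t]$. It controls $\sigma^\sharp$, $\partial_t\sigma^\sharp$ and $\nu\nabla^2\sigma^\sharp$ in $L^2_t$. Hence it controls $\sigma^\sharp$ in $L^\infty_t$ and $\sqrt\nu\nabla\sigma^\sharp$ in $L^2_t\cap L^4_t$. For $s=2$ it also controls $\sqrt\nu\nabla\sigma^\sharp$ in $L^\infty_t$.

The added zero-order term is bounded by $\mathcal T_s$. The data satisfy $\nu^{j/2}\|\nabla^j\sigma(2)\|_*\lesssim\epsilon^2$ for $j\le2$. By (H1) and (2.7), the $L^4(2,T)$ norm of $\|b\|_{\infty,\infty;5}$ is $\lesssim\epsilon\sqrt\nu$. So the last two terms are absorbed. ∎

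Since $\mathcal T_p\preceq\epsilon t^{-3/4}$, the lemma and its integral over $I_t$ give

$$
\|\nabla v\|_{2,p;5}\lesssim\epsilon t^{-1/4},\qquad \|w\|_{\infty,p;12}\lesssim\nu^{3/8}t^{-1/4},\tag{3.3}
$$

$$
\sqrt\nu\|\nabla^2v\|_{2,p;5}+\nu\|\nabla^3v\|_{2,p;4}\preceq_2\epsilon t^{-3/4}.\tag{3.4}
$$

This improves (H3).

Let $\mathfrak a_0=(1-\partial_z\pi_p^\flat(U^a))\circ Y|_{z=0}$ be the Taylor coefficient of the damped wave.

**Lemma 3.2.** *There is a function $\mathcal A\ge\epsilon/t$ with $\mathcal A\preceq_2\epsilon/t$ that has the following properties.*

*(a) $\mathcal A$ bounds*

$$
\|(\nabla v_p,\nabla_yv)\|_{\infty,\infty;1},\qquad \|\nabla_y(\nabla v,\nabla^\Phi v,\nabla^\Phi\pi)\|_{2,\infty},\qquad \|\nabla_y(b,\partial_t\Phi)\|_{L^\infty},
$$

$$
|\nabla^\Phi v|_{W^{1,\infty}},\qquad |D_t(J\mathfrak a_0)|_\infty,\qquad \hat\varrho+\sqrt\nu\varrho .
$$

*(b) $\mathcal S:=t^{1/2}\mathcal A$ bounds*

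$$
\varrho,\qquad \|v\|_{\infty,\infty;1},\qquad \nu^{-1/2}\big(\|(b,W)\|_{\infty,\infty;1}+\hat\varrho\big),\qquad \|(\nabla v,\sqrt\nu\nabla^2v,\nabla\pi,\nabla^2\pi)\|_{2,\infty;2}.
$$

*(c) $\mathcal G:=(\nu t)^{1/4}\mathcal A$ bounds*

$$
\|\nabla w\|_{2,\infty;1},\qquad \nu|\Delta^\Phi v|_\infty,\qquad |1-\partial_3^\Phi\pi-\mathfrak a_0|_\infty .
$$

*Proof.* Expand the potential parts by Lemma 2.1. In (a), the terms linear in $U^a$ are bounded by (2.4), since $Y_3$ is comparable to $z$. The others are $\lesssim\hat\varrho+\varrho^2\preceq\epsilon/t$. The rotational parts are bounded by (H2) and (2.7). On the boundary, $\nabla v$ is expressed by $\nabla_yv$ because $\sigma=0$. We also use $\partial_t\Phi=v-b\cdot\nabla\Phi$.

By (3.1) and (3.3),

$$
\|\nabla\pi'\|_{2,p;6}\preceq\nu^{3/8}/t,\qquad \|\nabla^2\pi'\|_{2,p;5}\preceq\epsilon\nu^{1/4}t^{-3/4}.
$$

These bounds, (3.4) and the trace inequality give the remaining claims. In the last entry of (c), replacing $U$ by $U^a$ costs $\hat\varrho\preceq\nu^{1/5}\nu^{1/4}t^{-3/4}$. ∎

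In particular

$$
\int_2^t(\mathcal A+\mathcal S^2)\lesssim\epsilon\log t.\tag{3.5}
$$

## 4 Estimates for Tangential Derivatives of Top Order

The bound in this section is large, but it loses only a small power of $\nu$ and $t$ per derivative. Let

$$
E=1+|h|_{H^N}+\|v\|_N,\qquad H=|h|_{H^{N+1/2}},\qquad L=t(1+\|\nabla v\|).
$$

**Proposition 4.1.** $\displaystyle E^2+\nu\int_2^t\|\nabla v\|_{N-1}^2\lesssim t^5\nu^{-28N/p}$.

*Proof.* Let $|\alpha|=N$, and write $[\partial^\alpha,f,g]=\partial^\alpha(fg)-f\partial^\alpha g-g\partial^\alpha f$.

A smooth function $c$ of $(\nabla Y,\nabla h\circ Y_h)$ is the sum of two parts. The first depends only on $\nabla Y$, and its derivatives are bounded by $\varrho$. The second is bounded in $H^s(\mathbb R^2)$ by $|h|_{H^{s+1}}$ at each depth. Moser's inequality therefore gives, at each depth,

$$
|[\partial^\alpha,c,f]|_2\lesssim\varrho|f|_{H^{N-1}}+E|\nabla_yf|_\infty.\tag{4.1}
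$$

*Step 1: good unknowns.* Put $\zeta=\partial^\alpha\eta$, $f_\alpha=\partial^\alpha f-\zeta\partial_3^\Phi f$, $V=v_\alpha$ and $Q=\pi_\alpha$. Since $\partial_3^\Phi\eta=0$ and the coefficients of $\partial_3^\Phi$ depend only on $Y$, we have $\|(\zeta,\partial_3^\Phi\zeta)\|_{\infty,2}\lesssim E$.

Differentiating the identities $\partial_kf=\partial_k\Phi\cdot\nabla^\Phi f$ and $D_t\Phi=v$ gives

$$
\partial^\alpha\nabla^\Phi f=\nabla^\Phi f_\alpha+\zeta\partial_3^\Phi\nabla^\Phi f+\mathcal C(f),\tag{4.2}
$$

$$
\partial^\alpha D_tv=D_tV+\zeta\partial_3^\Phi D_tv+(V-R_1)\cdot\nabla^\Phi v+[\partial^\alpha,b,\nabla v],
$$

where

$$
\mathcal C_i(f)=-A^k_i\big(\partial_k\partial^\alpha Y\cdot\nabla^\Phi f+[\partial^\alpha,\partial_k\Phi,\nabla^\Phi f]\big),\qquad R_1=D_t\partial^\alpha Y+[\partial^\alpha,b,\nabla\Phi].
$$

By (4.1),

$$
\|\mathcal C(f)\|\lesssim\varrho\|\nabla^\Phi f\|_{N-1}+E\|\nabla_y\nabla^\Phi f\|_{2,\infty}.
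$$

Taking $f=x_k$ in (4.2) gives

$$
\partial^\alpha A^k_j=-A^k_3\,\partial_j^\Phi\zeta+\mathcal C_j(x_k).\tag{4.3}
$$

Here $\mathcal C(x_k)$ is the sum of a term of size $\varrho$ in $L^\infty$ and a term of size $\varrho E$ in $L^\infty_zL^2_y$.

By (2.1) and (3.3), $E\approx1+\sum_\alpha(\|V\|+|\zeta|_2)$. Define

$$
D=\|\nabla^\Phi v\|_N+\|v\|_N+\|\nabla v\|_{N-1}+\sum_\alpha\|V\|_{H^1}.
$$

Then (4.2), Korn's inequality and the trace theorem give

$$
D\lesssim\sum_\alpha\|S^\Phi V\|+\nu^{-1/2}\mathcal SE+L,\qquad |v|_{H^{N+1/2}}+\nu^{-1}|\varpi|_{H^{N-1/2}}\lesssim D+\mathcal AH.\tag{4.4}
$$

Set

$$
\mathcal Z=(\mathcal A+\mathcal S^2)\Big(E^2+\frac{\nu H^2}t\Big)+\varrho E^{2-\frac1{2N}}+\frac{tL^2}\nu,\qquad E_*=E^{1-\frac1{2N}}+\mathcal SE+L .
$$

We call a term *admissible* if it is bounded by $(\kappa+C\epsilon)\nu D^2+C_\kappa\mathcal Z$ for every $\kappa>0$. Note that $\varrho\mathcal S\lesssim\mathcal A$. By Young's inequality the following terms are admissible:

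$$
\sqrt\nu\mathcal SED,\qquad \mathcal GE^{3/2}D^{1/2},\qquad \nu\mathcal AH(D+\mathcal AH),\qquad \big(E_*+\nu D+\nu\mathcal AH\big)\big((\varrho+\mathcal A)E+L\big).\tag{4.5}
$$

*Step 2: the transport field.* For $|\beta|=N-1$ let $B^k=\partial^\beta(A^k\cdot v)-\partial^\beta A^k\cdot v$. Then $\operatorname{div}B=-\partial^\beta A^k\cdot\partial_kv$, and

$$
\|B\|\lesssim E^{1-1/N},\qquad \|\nabla_yB\|+\|\operatorname{div}B\|\lesssim E+L.
$$

This controls $\partial_zB^3$, so $|B^3|_2\lesssim E_*$. On the boundary $A^3\cdot v=J\,h_t\circ Y_h$. Hence $|h_t|_{H^{N-1}}\lesssim E_*$, and at each depth

$$
|\partial_t\Phi|_{H^{N-1}}\lesssim E_*,\qquad |b|_{H^{N-1}}\lesssim|v|_{H^{N-1}}+E_*.\tag{4.6}
$$

*Step 3: the pressure.* With $M=v\otimes v$, we have

$$
-\Delta^\Phi\pi=\partial_k(A^k_iA^l_j\partial_lM^{ij}).
$$

We claim that the right side is $\operatorname{div}F$ with $\|F\|_{N-1}\lesssim\mathcal SE$. For $l\le2$ this is Moser's inequality. For $k=l=3$ we first use (3.2).

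The remaining terms have the form $\partial_k(c\,\partial_zM)$ with $k\le2$. Let $T_c$ be multiplication by the first part of $c$, plus the horizontal paraproduct with its second part. Then

$$
\partial_k(c\,\partial_zM)=\partial_z(\partial_kT_cM)+\partial_k\big((c-T_c)\partial_zM-T_{\partial_zc}M\big).
$$

Both brackets are bounded in $\|\cdot\|_{N-1}$ by $\|M\|_N+E\|\partial_zM\|_{2,\infty}\lesssim\mathcal SE$, which proves the claim. Since $\pi=\eta+\varpi$ on the boundary, the elliptic energy estimate gives

$$
\|(\nabla\pi,\nabla^\Phi\pi)\|_{N-1}+\|Q\|\lesssim E_*+\nu D+\nu\mathcal AH.\tag{4.7}
$$

*Step 4: the energy identity and the transport terms.* Write $S=S^\Phi v$. The boundary condition is $2\nu SA^3=\varpi A^3$. Apply $\partial^\alpha$ to the momentum equation and test with $V$:

$$
\begin{aligned}
&\frac12\frac d{dt}\|V\|^2+\int\nabla^\Phi Q\cdot V+2\nu\int\partial^\alpha(A^k_jS_{ij})\partial_kV^i+\nu\int\zeta\,\partial_3^\Phi\Delta^\Phi v\cdot V\\
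&\quad=\int_{z=0}\partial^\alpha(\varpi A^3)\cdot V-\int\big((V-R_1)\cdot\nabla^\Phi v+[\partial^\alpha,b,\nabla v]+\mathcal C(\pi)\big)\cdot V .
\end{aligned}\tag{4.8}
$$

In the last integral we use Moser's inequality at each depth, and (4.6). When $V$ or $|v|_{H^{N-1}}$ multiplies a low-order derivative of $v$, we put $\nabla v_p$ in $L^\infty$ and $\nabla w$ in $L^2_zL^\infty_y$. We then use

$$
\|V\|_{\infty,2}+\|v\|_{\infty,2;N-1}\lesssim(ED)^{1/2}.
$$

The integral is thus bounded by

$$
\mathcal AE(E+E_*)+\mathcal GE^{3/2}D^{1/2}+\sqrt\nu\mathcal SED+LE+\varrho E\|\nabla^\Phi\pi\|_{N-1},
$$

which is admissible.

*Step 5: the viscous terms.* Integrating $\partial_3^\Phi$ by parts bounds the fourth term of (4.8) by $\mathcal GE^{3/2}D^{1/2}+\sqrt\nu\mathcal SED$.

By (4.1)–(4.3), the third term equals

$$
2\nu\|S^\Phi V\|^2-2\nu\int\partial_j^\Phi\zeta\,S_{ij}\partial_3^\Phi V^i
$$

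up to admissible terms. To remove the derivative from $\zeta$ we use

$$
\begin{aligned}
\int S_{ij}\big(\partial_j^\Phi\zeta\,\partial_3^\Phi V^i-\partial_3^\Phi\zeta\,\partial_j^\Phi V^i\big)
&=\int_{z=0}\zeta S_{ij}(A^3_j\partial_3^\Phi-A^3_3\partial_j^\Phi)V^i\\
&\quad-\int\zeta\big(\partial_j^\Phi S_{ij}\,\partial_3^\Phi V^i-\partial_3^\Phi S_{ij}\,\partial_j^\Phi V^i\big).
\end{aligned}
$$

The operator in the boundary integral is tangential. By $H^{1/2}$–$H^{-1/2}$ duality that integral is $\lesssim\mathcal AHD$. The last integral, and the one containing $\partial_3^\Phi\zeta$, are $\lesssim\nu^{-1/2}\mathcal SED$. After multiplication by $\nu$, all are admissible.

Finally, $|[\partial^\alpha,A^3]\varpi|_{H^{-1/2}}\lesssim\nu(\mathcal AH+\varrho D)$. So the boundary integral in (4.8) equals $\int_{z=0}\partial^\alpha\varpi\,A^3\cdot V$ up to admissible terms.

*Step 6: the pressure term.* Let

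$$
K^k=\sum_{1\le|\beta|\le N-2}\binom\alpha\beta\partial^\beta A^k\cdot\partial^{\alpha-\beta}v .
$$

Apply $\partial^\alpha$ to $\partial_k(A^k\cdot v)=0$, and use (4.3) and $\partial_kA^k=0$. This gives

$$
\partial_k(A^k\cdot V+K^k)=R_0:=-\mathcal C_j(x_k)\partial_kv^j-\sum_{|\beta|=N-1}\binom\alpha\beta\partial^\beta A^k\cdot\partial_k\partial^{\alpha-\beta}v .
$$

We have

$$
\|R_0\|\lesssim\mathcal AE+L,\qquad \|K\|_1\lesssim(\varrho+\mathcal A)E,
$$

$$
|K^3|_{H^1}\lesssim\varrho D+\mathcal AH,\qquad |K^3|_2\lesssim(ED)^{1/2}+\mathcal AE.
$$

Integration by parts gives

$$
\int\nabla^\Phi Q\cdot V=\int_{z=0}Q(A^3\cdot V+K^3)-\int QR_0-\int K\cdot\nabla Q .
$$

In the last integral we move one horizontal derivative off $\nabla\partial^\alpha\pi$ and off $\nabla\zeta$. Both interior integrals are then admissible, by (4.5) and (4.7).

On the boundary, $Q=(1-\partial_3^\Phi\pi)\zeta+\partial^\alpha\varpi$. The term $\partial^\alpha\varpi\,A^3\cdot V$ cancels the one left in Step 5. The term $\partial^\alpha\varpi\,K^3$ is admissible by (4.4). By Lemma 3.2(c), replacing $1-\partial_3^\Phi\pi$ by $\mathfrak a_0$ also produces an admissible term.

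Now differentiate the boundary identities $A^3\cdot v=A^3\cdot\partial_t\Phi$ and $A^3\cdot\partial_j\Phi=0$ for $j=1,2$. We obtain

$$
\begin{aligned}
A^3\cdot V+[\partial^\alpha,A^3,v]&=A^3\cdot D_t\partial^\alpha\Phi+[\partial^\alpha,A^3,\partial_t\Phi]\\
&\quad+b^j[\partial^\alpha,A^3,\partial_j\Phi]-\zeta A^3\cdot\partial_3^\Phi v .
\end{aligned}
$$

No high-order trace of $v_h$ remains on the right. Since $Y_3=0$ on the boundary, (4.1) and (4.6) give

$$
|A^3\cdot V+K^3-JD_t\zeta|_2\lesssim\mathcal AE+\varrho E_*.
$$

By Lemma 3.2(a), the pressure term is therefore $\frac12\frac d{dt}\int_{z=0}J\mathfrak a_0\zeta^2$ plus admissible terms.

*Step 7: conclusion.* The Kato–Ponce commutator estimate for $h_t+u_h\cdot\nabla h=u_3$, together with (4.4), gives $H'\lesssim\mathcal AH+D$. Hence

$$
\frac d{dt}\frac{\nu H^2}t\le-\frac{\nu H^2}{t^2}+C\frac{\nu HD}t+C\mathcal Z\le C\nu D^2+C\mathcal Z.
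$$

For a small fixed $c_1>0$ let

$$
\mathbf E=1+\sum_\alpha\Big(\|V\|^2+\int_{z=0}J\mathfrak a_0\zeta^2\Big)+c_1\frac{\nu H^2}t .
$$

We have shown that $\mathbf E'+c\nu D^2\le C\mathcal Z$. Also $\mathbf E(2)\lesssim1$ by (1.4), because $|\partial^\beta Y_3|\lesssim|z|$.

Let $\mathbf M=\sup_{[2,t]}\mathbf E+\nu\int_2^tD^2$. Gronwall's inequality with (2.1), (2.6) and (3.5) yields

$$
\mathbf M\lesssim t^{C\epsilon}\big(t^4\nu^{-2}+\nu^{-7/p}\mathbf M^{1-\frac1{4N}}\big).
$$

This proves the proposition. ∎

Moser's inequality and (2.5) give $\|(\nabla\Phi^Tv,\mathsf GW)\|_{N-1}\lesssim E^2$. The difference of these two fields is $\nabla(\phi\circ\Phi)$, so $|U|_{H^{N-2}}\lesssim E^2$. With $\lambda_*=\nu^{-30/p}t^{20/N}\lessapprox1$, we conclude that

$$
|P_{>\lambda_*}U|_{H^{60}}+\|P_{>\lambda_*}v\|_{60}+\Big(\int_2^t\|P_{>\lambda_*(t)}\nabla v\|_{60}^2\Big)^{1/2}\lesssim\nu^2t^{-2}.\tag{4.9}
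$$

Thus a bounded number of horizontal derivatives costs only a factor $\lessapprox1$. In particular $|U|_{H^{60}}+\|v\|_{60}\lessapprox1$.

## 5 Estimates for the Vorticity Layer

In this section we improve (H2). By Appendix A, for every divergence-free $\beta$ tangent to the boundary,

$$
\int\partial_tm\cdot\beta+\nu\int\nabla m:\nabla\beta=\int(\mathcal Q+F):\nabla\beta+\int f\cdot\beta-2\nu\int_{z=0}(\nabla h_t+\tau)\cdot\beta_h.\tag{5.1}
$$

Here

$$
\mathcal Q=W\otimes\mathsf GW,\qquad F=b'\otimes m+\nu O(\varrho)\nabla m,
$$

$$
f=-m_j\nabla b'^j+O(\varrho)\,W\otimes W+\nu O(\varrho)\nabla m,\qquad \tau=\nabla_y(J\,h_t\circ Y_h-h_t)-v\cdot\nabla_yA^3 .
$$

We extend horizontal components evenly in $z$ and vertical components oddly. Then

$$
\begin{aligned}
m&=e^{\nu(t-2)\Delta}m(2)+m_L+\int_2^t\mathcal K(t-t')\tau\,dt'\\
&\quad+\int_2^te^{\nu(t-t')\Delta}\mathbb P\big(f-\operatorname{div}(\mathcal Q+F)\big)dt',
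\end{aligned}\tag{5.2}
$$

where $\mathcal K(t)g=-4\nu\,\mathbb Pe^{\nu t\Delta}(g\,\delta_{z=0})$ and $m_L=\int_2^t\mathcal K(t-t')\nabla h_t\,dt'$.

With $(\theta_1,\theta_2,\theta_3)=(\frac14,\frac34,1)$, the heat kernel gives

$$
\begin{gathered}
\|e^{\nu t\Delta}g\|_{(j)}\lesssim(\nu t)^{\frac14-\theta_j}\|g\|_{(1)},\\
\|\mathcal K(t)g\|_{(j)}+t\|\mathcal K'(t)g\|_{(j)}\lesssim\nu(\nu t)^{-\theta_j}|g|_{W^{30,p}} .
\end{gathered}\tag{5.3}
$$

One horizontal derivative is spare in the third norm, so $\theta_3$ may be replaced by any number in $[\frac34,1]$. The bounds for $j=1,2$ also hold with $L^2$ in place of $W^{30,p}$.

The source of $m_L$ is a time derivative, which expresses its oscillation. Split $\mathcal K=\mathcal K_0+\mathcal K_1$, with $\mathcal K_0=\chi_0(t)\mathcal K$, and integrate by parts:

$$
m_L=-\mathcal K_1(t-2)\nabla h_0+\int_2^t\big(\mathcal K_0(t-t')\nabla h_t+\mathcal K_1'(t-t')\nabla h\big)dt' .\tag{5.4}
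$$

For $\theta<1$ the kernels here are bounded by $\nu^{1-\theta}\min(t^{-\theta},t^{-1-\theta})$, which is integrable.

### 5.1 Energy Estimates

**Lemma 5.1.** *We have $\|m\|\lessapprox\nu^{3/4}$, $\operatorname{Av}_2\|\nabla m\|\lessapprox\nu^{1/4}$ and $\|\nabla v\|_5+\sqrt\nu\|\nabla^2v\|\lessapprox1$.*

*Proof.* By (5.4), $\|m_L\|+\sqrt\nu\|\nabla m_L\|\lessapprox\nu^{3/4}$. By Lemma 3.2,

$$
\|\mathcal Q+F\|\lesssim\sqrt\nu\mathcal S\|m\|+\nu\varrho\|\nabla m\|,\qquad \|f\|\lesssim\mathcal A\|m\|+\nu\varrho\|\nabla m\|,
$$

$$
|\tau|_2\lesssim\varrho(|U|_{20,2}+\|m\|_{H^1}).
$$

Test the equation of $n=m-m_L$ with $n$, and use

$$
\nu|n|_2\lesssim\nu^{3/4}(\|n\|+\sqrt\nu\|\nabla n\|).\tag{5.5}
$$

We obtain, for some $M\lessapprox\nu^{3/4}$,

$$
\frac d{dt}\|n\|^2+\nu\|\nabla n\|^2\lesssim(\mathcal A+\mathcal S^2)(\|n\|^2+M^2)+\varrho M\|n\| .
$$

Since $\|n(2)\|\lesssim\nu^{3/4}$, (2.6) and (3.5) give $\|n\|^2+\nu\int_2^t\|\nabla n\|^2\lessapprox\nu^{3/2}$. This proves the first two bounds. With (4.9) it also gives $\int_2^te^{t'-t}\mathcal T_2^2\lessapprox1$, and Lemma 3.1 gives the last bound. ∎

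### 5.2 Critical Estimates

**Proposition 5.2.** *The bounds (H2) hold with $C\epsilon^2$ in place of $\epsilon$.*

*Proof.* We must bound each term of (5.2) in $\|\cdot\|_{(j)}$ by $\epsilon^2\nu(\nu t)^{-\theta_j}$. The bound is pointwise in time for $j=1$ and on average for $j=2,3$.

*The data.* We have $m(2)=\mathbb Pg_0$ with $g_0=\nabla\Phi^Tw_0\circ\Phi$. By (1.4),

$$
\|g_0\|_{1,p;30}\lesssim\epsilon^2\nu,\qquad \|g_0\|_{(1)}+\sqrt\nu\|g_0\|_{(2)}\lesssim\epsilon^2\nu^{3/4}.
$$

The first bound suffices for $t\ge3$, and the second for $t\le3$.

*The term $m_L$.* The first term of (5.4) is bounded by (5.3). By (2.6), the integral is $\lesssim\epsilon^2\nu^{3/4}t^{-1/2}$ for $j=1$, and $\preceq\epsilon^2\nu^{1/4}t^{-1+6/p}$ for $j=2$. For $j=3$ we take $\theta_3=9/10$ and get $\preceq\nu^{1/10-7/p}/t$.

*Bounds on the other sources.* From (H1), (H2), (2.6) and (2.7),

$$
\|\mathcal Q+F\|_{(1)}\preceq\epsilon^2\nu^2\ell^{-3/2},\qquad \|(F,f)\|_{(1)}\preceq\nu^{6/5}t^{-1-\gamma}\langle\ell\rangle^{-1/2},
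$$

$$
\|\nabla_y(\mathcal Q+F)\|_{2,p;29}\preceq\epsilon^2\nu^2\min(\ell^{-3/2},\ell^{-5/2}),\qquad |\tau|_{W^{30,p}}\preceq\epsilon^2t^{-6/5}.
$$

In the products $b'm$ and $m\nabla b'$ we used the averaged bound on $\hat\varrho$. In the other terms of $F$ and $f$ we used its pointwise bound. Lemma 5.1 gives in addition

$$
\int_2^t\|f\|\,dt'\lessapprox\nu^{19/20}.\tag{5.6}
$$

To estimate (5.2) on $I_t$, we split the sources at $t'=t/4$.

*The part $t'\ge t/4$.* For $f$ and $\tau$ we use (5.3) and Young's inequality in time, with $\theta_3=9/10$ for $\tau$. The pointwise bound for $j=1$ follows from Hölder's inequality.

For $\operatorname{div}(\mathcal Q+F)$ and $j=1$, the kernel is $(\nu(t-t'))^{-1/2}$, and Hölder's inequality applies because $r>2$. Maximal regularity bounds $\nabla m$ and $\nabla\nabla_ym$ by $\nu^{-1}$ times the norms of $\mathcal Q+F$ and $\nabla_y(\mathcal Q+F)$. For $\nabla_ym$ in $L^\infty_z$ the kernel is $(\nu(t-t'))^{-3/4}$, which gives $t\ell^{-3/2}\cdot\epsilon^2\nu^2\ell^{-5/2}=\epsilon^2/t$.

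*The part $t'\le t/4$.* By (5.3) it suffices to prove the bound $\epsilon^2\nu\ell^{-1/2}$ in $\|\cdot\|_{(1)}$ at time $3t/8$. The source $\tau$ is integrable in time, so its contribution obeys this bound. The divergence term contributes

$$
\ell^{-1}\int_2^t\|\mathcal Q+F\|_{(1)}\lesssim\epsilon^2\nu\ell^{-1/2}.
$$

The source $f$ contributes $\lesssim\nu^{6/5}$, which is enough when $\ell\le\nu^{-1/5}$. When $\ell\ge\nu^{-1/5}$ we use (5.6) and the $L^2_y\to W^{30,p}_y$ smoothing. The contribution is then $\lessapprox\nu^{19/20}\ell^{-1+2/p}$. Since $t=\ell^2/\nu$, this is at most $\nu^{1/40}\cdot\nu\ell^{-1/2}$. ∎

## 6 Estimates for the Wave

In this section we improve (H1).

### 6.1 The Equation for the Error

Consider pairs $\mathbf X=(U,m)$, with $m$ divergence free and tangent to the boundary, and the real $L^2$ scalar product. To such a pair we associate $\mathsf u=\nabla e^{z\Lambda}\psi+m$. Then $\|\nabla\mathsf u\|\approx|\Lambda^{3/2}\psi|_2+\|\nabla m\|$. The weak form of (1.1) linearized at rest is $\mathfrak F=0$, where

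$$
\mathfrak F(\mathbf X,\mathbf X')=\langle\mathcal LU,U'\rangle+\langle\partial_tm,m'\rangle+2\nu\int S\mathsf u:S\mathsf u' .
$$

The letter $\mathfrak r$ denotes any nonnegative function with $\operatorname{Av}_2\mathfrak r\lessapprox\nu^{3/4}t^{-1-2\gamma}$. A linear form in $\mathbf X'$ is *negligible* if it is bounded by

$$
\mathfrak r\,\big(|U'|_{H^4}+\|m'\|+\ell_1\|\nabla\mathsf u'\|\big).
$$

We write $\equiv$ for equality up to negligible forms.

Interpolating between the $L^2$ bounds of Lemma 5.1 and the $L^p$ bounds (H2) and (3.3) gains a small power of $t$:

$$
\|(m,W)\|_{2,q}\lessapprox\nu^{3/4}t^{-2\gamma},\qquad \|\nabla(m,W)\|_{2,q}+|v|_q+|U|_{20,q}\lessapprox t^{-2\gamma}.\tag{6.1}
$$

Since $L^p\cdot L^q\subset L^2$, it follows that

$$
\|\mathcal Q\|\le\ell\,\mathfrak r,\qquad \|\nabla_y\mathcal Q\|\le\mathfrak r.\tag{6.2}
$$

The same holds for $w\otimes w$.

**Lemma 6.1.** *The solution satisfies $\mathfrak F(\mathbf X,\mathbf X')\equiv\langle\mathcal N(U),U'\rangle+\int\mathcal Q:\nabla m'$.*

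*Proof.* The equation for $h$ is exact, because $h_t=G(h)\psi$.

For $U'=0$ we compare (5.1) with

$$
2\int S\mathsf u:Sm'=\int\nabla m:\nabla m'+2\int_{z=0}\nabla\Lambda\psi\cdot m'_h.
$$

The sources satisfy

$$
\|(F,f)\|\lesssim\hat\varrho\big(\|m\|_{2,q}+\nu\|\nabla m\|_{2,q}\big)+\nu\varrho_a\|\nabla m\|+\varrho\|W\otimes W\|\le\ell_1\mathfrak r,
$$

$$
|\tau|_2+|\nabla(h_t-\Lambda\psi)|_2\lesssim\varrho(|U|_{20,q}+|v|_q).
$$

By (5.5) and (6.1) their contributions are negligible.

For the equation of $\psi$, let $\chi$ be harmonic in $\Omega_t$ with $\mathbf N\cdot\nabla\chi=\Lambda\psi'$ on the surface. Appendix A gives

$$
\begin{aligned}
\langle\operatorname{Im}(\mathcal LU-\mathcal N(U)),\Lambda^{1/2}\psi'\rangle&=\int_{\Omega_t}\big(\nabla^2\chi(w,w)-2\nabla^2\phi(w,\nabla\chi)\big)\\
&\quad-2\nu\int_{\Sigma_t}u\cdot\partial_{\mathbf n}\nabla\chi .
\end{aligned}\tag{6.3}
$$

With $\chi'=e^{z\Lambda}\psi'$ we have $\nabla\chi^\flat=\nabla\chi'-(I-\mathbb P)((\mathsf E-I)\nabla\chi^\flat)$. Hence, for $1\le j\le3$ and $q'$ conjugate to $q$,

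$$
\|\nabla^j\chi^\flat\|\lesssim|U'|_{H^4},\qquad \|\nabla^j(\chi^\flat-\chi')\|_{2,q'}\lesssim\varrho|U'|_{H^4}.
$$

The term containing $\nabla^2\phi$ is $\lesssim\varrho\|w\|_{2,q}|U'|_{H^4}$. By harmonicity, every entry of $\nabla^2\chi$ is a sum of horizontal derivatives of $\nabla\chi$. Since $\partial_j^\Phi=\partial_j+O(\varrho)\nabla$, integration by parts bounds the term $\nabla^2\chi(w,w)$ by

$$
\big(\|\nabla_y(w\otimes w)\|+\varrho\|w\otimes w\|\big)|U'|_{H^4}.
$$

Both terms are negligible.

It remains to compare the last integral in (6.3) with

$$
\int_{z=0}\mathsf u\cdot\partial_z\nabla\chi'=\int S\mathsf u:\nabla^2\chi'.
$$

We replace $\mathbf N\cdot\nabla\nabla\chi$ by $\partial_z\nabla\chi'$ and $\Gamma(U)$ by its linear part. In the rotational part we change variables by $Y_h$, remove $J$ and $Y_h$ from the test function, and replace $w$ by $m$ using (2.5). The total error is bounded by $|U'|_{H^4}$ times

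$$
\varrho\big(|v|_q+|U|_{20,q}+\|(W,\nabla W)\|_{2,q}\big)+\varrho_a|w|_2.
$$

After multiplication by $\nu$ it is negligible. ∎

Next we correct $U^a$ to an approximate solution of this equation.

**Lemma 6.2.** *There is $\mathbf X^a=(U^a+U^c,m^a)$ such that $\mathfrak F(\mathbf X^a,\mathbf X')\equiv\langle\mathcal N(U^a),U'\rangle$ and*

$$
\|m^a\|\lesssim\nu^{3/4},\qquad |U^c|_{H^N}\lesssim\nu^{1-4/p},\qquad |U^c|_{50,p}\lesssim\nu\varrho_a .
$$

*Proof.* The quadratic part of $\mathcal N$ is

$$
\mathcal N_2=-\nabla\cdot(h\nabla\psi)-\Lambda(h\Lambda\psi)+\tfrac i2\Lambda^{1/2}\big((\Lambda\psi)^2-|\nabla\psi|^2\big).\tag{6.4}
$$

Localize its three frequencies dyadically, and let $\lambda_-$ and $\lambda_+$ be the smallest and largest scales. In terms of $U$ and $\bar U$, the symbols are $O(\lambda_-^{1/2}\lambda_+)$. The phases $|\xi|^{1/2}\pm|\xi'|^{1/2}\pm|\xi-\xi'|^{1/2}$ have modulus $\gtrsim\lambda_-^{1/2}$.

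Take the smallest frequency and one other as independent variables. Each derivative of the quotient of symbol by phase then costs the inverse of the corresponding scale. So the kernel of the quotient has $L^1$ norm $\lesssim\lambda_+$.

Bernstein's inequality gains $\lambda_-^{2/p}$, which allows us to sum. We obtain a symmetric real bilinear operator $\mathsf B$ such that

$$
\mathcal L\mathsf B(f,g)=\mathcal N_2(f,g)+\mathsf B(\mathcal Lf,g)+\mathsf B(f,\mathcal Lg),
$$

$$
|\mathsf B(f,g)|_{W^{k,s}}\lesssim|f|_{W^{k+3,s}}|g|_{W^{k+3,p}}\qquad(s=2,p).
$$

In particular $\mathcal L(U^E-\mathsf B(U^E,U^E))$ is integrable in time. This recovers the scattering of [GMS]: $e^{it\Lambda^{1/2}}U^E$ is bounded and convergent in $H^{N+2}$.

Let $U^b=\mathsf B(U^a,U^a)-\Theta\mathsf B(U^E,U^E)$, and write $\mathcal N_{\ge3}=\mathcal N-\mathcal N_2$. Then

$$
\begin{aligned}
\mathcal N(U^a)-\Theta\mathcal N^E-\mathcal LU^b&=\big[\mathcal N_{\ge3}(U^a)-\Theta\mathcal N_{\ge3}(U^E)\big]\\
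&\quad-2\big[\mathsf B(\Theta\mathcal N^E,U^a)-\Theta\mathsf B(\mathcal N^E,U^E)\big]\\
&\quad-2\mathsf B(d(\Lambda)U^a,U^a)+d(\Lambda)\Theta\mathsf B(U^E,U^E).
\end{aligned}
$$

The two brackets are at least cubic and vanish when $\Theta$ is replaced by $1$. By (2.2), the right side is bounded in $L^2$ by

$$
\min(\nu t,1)t^{-2+7/p}\le\nu^{3/4}t^{-5/4+7/p},
$$

so it is negligible. In the same way,

$$
|U^b|_{H^N}\lesssim\nu^{1-4/p},\qquad |U^b|_{50,p}\lesssim\nu\varrho_a,\qquad |\Lambda U^b|_{H^1}\lesssim\varrho_a.
$$

The viscous term of $(U^b,0)$ is a boundary integral bounded by $\nu|\Lambda^{3/2}U^b|_2|\mathsf u'|_2$. It is negligible by (5.5).

Appendix A constructs from Lamb's modes an operator $\mathbb L$ such that

$$
\mathfrak F(\mathbb LU^a,\mathbf X')=\langle\mathbb L\Theta\mathcal N^E,\mathbf X'\rangle,\qquad \|\mathbb Lg-(g,0)\|\lesssim\nu^{3/4}|\Lambda^{9/8}g|_2 .
$$

The first component of $\mathbb Lg$ is $g+i\operatorname{Re}\Lambda^{-1/2}d(\Lambda)g$. Since $|\Lambda^{9/8}\Theta\mathcal N^E|_2\lesssim\varrho_a$, we can take $\mathbf X^a=\mathbb LU^a+(U^b,0)$. ∎

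Let $\tilde{\mathbf X}=(\tilde U,\tilde m)=\mathbf X-\mathbf X^a$. Then $\|\tilde{\mathbf X}(2)\|\lesssim\nu^{3/4}$, and $\tilde U$ obeys the bound (4.9). By Lemma 2.1, (H1) and (4.9),

$$
|\mathcal N(U)-\mathcal N(U^a)-\mathcal N'(U^a)\tilde U|_2\lesssim\hat\varrho\,|\hat U|_{8,q}+\varrho_a|U^c|_{H^9}\le\mathfrak r,
$$

because $|\hat U|_{8,q}\lessapprox\nu^{7/10}t^{-1/p}$. Therefore

$$
\mathfrak F(\tilde{\mathbf X},\mathbf X')\equiv\langle\mathcal N'(U^a)\tilde U,U'\rangle+\int\mathcal Q:\nabla m' .\tag{6.5}
$$

### 6.2 Energy Estimates

**Lemma 6.3.** *Uniformly in time, $\|\tilde{\mathbf X}\|^2+\nu\int_2^t\|\nabla\tilde{\mathsf u}\|^2\lesssim\nu^{3/2-C_0/p}$.*

*Proof.* Let $(\mathsf v,Z)=\Gamma(U^a)|_{z=0}$ and $G=G(h^a)$. Put

$$
\omega=\tilde\psi-Z\tilde h,\qquad \mathfrak a=1+Z_t+\mathsf v\cdot\nabla Z.
$$

The derivative of $G(h)\psi$ with respect to $h$ is $\tilde h\mapsto-G(Z\tilde h)-\nabla\cdot(\mathsf v\tilde h)$; see [L]. Hence the equation $\mathcal L\tilde U=\mathcal N'(U^a)\tilde U$ reads

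$$
\tilde h_t+\nabla\cdot(\mathsf v\tilde h)=G\omega,\qquad \omega_t+\mathsf v\cdot\nabla\omega+\mathfrak a\tilde h=0 .
$$

We use the energy

$$
2\mathcal E=\int\mathfrak a\tilde h^2+\int\omega G\omega+\|\tilde m\|^2.
$$

Let $\omega^\flat$ be the flattened harmonic extension of $\omega$. For any extension of a function $g$, we have $\int gG\omega=\int\mathsf E\nabla\omega^\flat\cdot\nabla g$. Use this with $g=\omega^\flat$ and $g=\mathsf v\cdot\nabla_y\omega^\flat$. The inviscid terms then contribute to $\mathcal E'$ at most

$$
C\big(|(\mathfrak a_t,\nabla\mathsf v,\nabla h^a_t)|_\infty+|\mathsf v|_\infty|(\nabla\mathfrak a,\nabla^2h^a)|_\infty\big)\mathcal E\lesssim\epsilon\min(1/t,\varrho_a)\,\mathcal E,
$$

by (2.4) and Lemma 2.1.

The other terms of (6.5) are tested against the gradient of $\mathcal E$, which is

$$
U'=\mathfrak a\tilde h-ZG\omega+i\Lambda^{-1/2}G\omega,\qquad m'=\tilde m.
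$$

The variational formula with flat harmonic extensions $g$ gives $|U'-\tilde U|_{H^4}\lesssim\varrho_a|\tilde U|_{H^8}$. Also

$$
|\tilde U|_2\lesssim\mathcal E^{1/2}+\varrho_a|\tilde h|_{H^1}.
$$

Applying (4.9) first to $\tilde h$ and then to $\tilde U$ gives $|\tilde U|_{H^8}\lessapprox\mathcal E^{1/2}+\nu^2t^{-2}$. By Korn's inequality and (6.2),

$$
\mathcal E'+c\nu\|\nabla\tilde{\mathsf u}\|^2\le\big(C\epsilon\min(1/t,\varrho_a)+t^{-3/2}\big)\mathcal E+\mathfrak r\,\mathcal E^{1/2}+t\mathfrak r^2 .
$$

The coefficient of $\mathcal E$ has integral $\lesssim1+\epsilon\log(1/\nu)$ on $[2,\infty)$. Moreover,

$$
\Big(\int\mathfrak r\Big)^2+\int t\mathfrak r^2\lesssim\nu^{3/2-C_0/p}.
$$

Gronwall's inequality finishes the proof. ∎

### 6.3 Decay Estimates

**Proposition 6.4.** *The bounds (H1) hold with their right sides multiplied by $\nu^{1/40}$.*

*Proof.* The $L^2$ bound follows from Lemmas 6.2 and 6.3. Lemma 6.2 also handles $U^c$ in the other two bounds, and (4.9) handles the frequencies $\lambda>\lambda_*$ of $\tilde U$.

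Fix $t$ and $\lambda\le\lambda_*$. Put

$$
U_\lambda=P_\lambda\tilde U,\qquad e=\|P_\lambda\tilde{\mathbf X}\|,\qquad \mathsf d=\|\nabla P_\lambda\tilde{\mathsf u}\|.
$$

By Lemma 6.3 the term $\mathcal N'(U^a)\tilde U$ is now negligible. So (6.5) and (6.2) give

$$
(e^2)'+c\nu\mathsf d^2\le\mathfrak r(e+\lambda^{-1}\mathsf d),\qquad |\mathcal LU_\lambda|_2\le C\nu\lambda\mathsf d+\mathfrak r .
$$

To recover dissipation for the height, we use

$$
\frac d{dt}\int h_\lambda\psi_\lambda\le-|h_\lambda|_2^2+C\lambda^{-2}\mathsf d^2+C\lambda^{-1/2}e\,|\mathcal LU_\lambda|_2 .
$$

Let $\omega_\lambda=\nu\lambda^2\langle\lambda\rangle^{-3}$ and $\mathsf e=e^2+c_2\omega_\lambda\int h_\lambda\psi_\lambda$, with $c_2$ small. Then $\mathsf e\approx e^2$ and

$$
\mathsf e'+c(\omega_\lambda\mathsf e+\nu\mathsf d^2)\le\frac{\mathfrak r^2}{\nu\lambda^2}.
$$

Put $T_\lambda=\min(t,1/(\nu\lambda^2))$. We claim that

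$$
\sup_{I_t}e^2+\int_{I_t}\big(T_\lambda^{-1}e^2+T_\lambda|\mathcal LU_\lambda|_2^2\big)\lessapprox\nu^{3/2}\langle\lambda\ell\rangle^{-2-8\gamma}.\tag{6.6}
$$

If $\lambda\ell\le1$ or $t\le8$, this follows from Lemma 6.3. Otherwise we integrate the differential inequality from $t/4$. This gives the bound

$$
\nu^{3/2}\big(e^{-c\omega_\lambda t}+(\lambda\ell)^{-2}t^{-4\gamma}\big)
$$

in the sense of $\lessapprox$, which implies (6.6).

The dispersive bound of Section 2.2 and the $TT^*$ argument give the non-endpoint Strichartz estimate

$$
\|U_\lambda\|_{L^q(I;L^p)}\lesssim\lambda^{\frac3{2q}}\Big(\inf_I|U_\lambda|_2+\int_I|\mathcal LU_\lambda|_2\Big)
$$

on any interval $I$. Divide $I_t$ into windows of length comparable to $T_\lambda$, using a single window if $I_t$ is shorter. On each window, passing from $L^q$ to $L^2$ in time costs $T_\lambda^{1/p}\le(\nu\lambda^2)^{-1/p}$. Summing the squares and using (6.6), we get

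$$
\|U_\lambda\|_{L^2(I_t;L^p)}+\|U_\lambda\|_{L^\infty(I_t;L^p)}\lessapprox\nu^{3/4}\lambda^{\frac34-\frac4p}\langle\lambda\ell\rangle^{-1-4\gamma},
$$

where the $L^\infty$ bound follows from Bernstein's inequality.

Since $\frac13+\frac34-\frac4p>1+4\gamma$, we can sum over $\lambda$:

$$
|\tilde U|_{50,p}+t^{1/2}\operatorname{Av}_2|\tilde U|_{50,p}\lessapprox\nu^{3/4}\langle\ell\rangle^{-1-4\gamma}\lessapprox\nu^{3/4}t^{-2\gamma}\langle\ell\rangle^{-1}.
$$

Passing to $\operatorname{Av}_r$ by interpolation costs $t^{1/N}$. Finally, $t^{-1/2}\langle\ell\rangle^{-1}\approx\nu^{-1/2}\ell_1/t$. The proposition follows once $C_0/p<1/50$ and $C_0/N<\gamma$. ∎

## 7 Global Existence and Convergence Rates of the Inviscid Limit

*Proof of Theorem 1.1.* At $t=2$, (1.4) gives

$$
|\hat U|_{H^{60}}\lesssim\nu^{3/4},\qquad \|m\|_{(1)}\lesssim\epsilon^2\nu^{3/4},\qquad \|\nabla v\|_{2,p}\lesssim\epsilon^2.
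$$

So (H1)–(H3) hold strictly near $t=2$. The quantities involved are continuous in time. The bounds are improved by (3.3) and Propositions 5.2 and 6.4, with constants independent of $T$. Hence they hold on the maximal interval of existence.

On bounded time intervals, $|h|_{H^4}+\|u^\flat\|_{H^2}$ is bounded by Proposition 4.1 and Lemma 5.1. The slope stays small by (2.6). By Lemma B.1 the solution is global.

The first estimate in (1) follows from Lemmas 6.2 and 6.3, since $\|w\|\lesssim\|m\|$. The symbol of $\Theta-e^{2\nu t\Delta}$ is $O(\nu^{1/2}\langle k\rangle^2)$ uniformly in $t$, and $U^E$ is bounded in $H^2$. This gives the second estimate.

By (2.2), $|U^a-U^E|_{W^{20,p}}\lesssim\nu^{1-3/p}$. Together with (H1), Lemma 2.1 and (3.3), this proves (2). Part (3) follows from (2.4), (2.6), (H1) and (3.3). ∎

*Proof of Corollary 1.2.* We have

$$
\int_{\Omega_t}|u|^2+\int h^2=(1+O(|\nabla h|_\infty))|U|_2^2+\|w\|^2.
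$$

The limit follows from parts (1) and (3) of the theorem and the convergence of the profile $f(t)=e^{it\Lambda^{1/2}}U^E$.

Also,

$$
|U-U^E|_2=|(1-e^{2\nu t\Delta})f(t)|_2+O(\nu^{1/2}).
$$

The first term on the right is $\lesssim\nu t$. At $t=\tau/\nu$ it tends to $|(1-e^{2\tau\Delta})f_\infty|_2$. This is positive, because conservation of the inviscid energy gives $f_\infty\ne0$. ∎

## Appendix A. Derivation of the Equations

**The equation (5.1).** Test (1.1) with the field $\varphi$ defined by $\varphi\circ\Phi=\nabla\Phi\,\beta$. It is divergence free and tangent to $\Sigma_t$. With $\vartheta=\nabla\Phi^Tv$,

$$
\nabla\Phi^TD_tv=\partial_t\vartheta+b\cdot\nabla\vartheta+\vartheta_j\nabla b^j-\tfrac12\nabla|v|^2 .
$$

The map $\vartheta\mapsto b\cdot\nabla\vartheta+\vartheta_j\nabla b^j$ preserves gradients. The fields $\vartheta$, $m$ and $\mathsf GW$ differ by gradients. So, modulo gradients, the $k$-th component of the expression is

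$$
\partial_tm_k+b'\cdot\nabla m_k+m_j\partial_kb'^j+W\cdot\nabla(\mathsf GW)_k-\tfrac12W\cdot(\partial_k\mathsf G)W .
$$

Since $\Pi Su\,\mathbf n=0$ on the surface,

$$
-\int_{\Omega_t}\Delta u\cdot\varphi=\int_{\Omega_t}\operatorname{curl}u\cdot\operatorname{curl}\varphi+2\int_{\Sigma_t}(\varphi\cdot\nabla u)\cdot\mathbf n .
$$

In our coordinates the right side is

$$
\int\mathsf G\operatorname{curl}m\cdot\operatorname{curl}(\mathsf G\beta)+2\int_{z=0}\beta^j\partial_jv\cdot A^3.
$$

Finally, $\int\operatorname{curl}m\cdot\operatorname{curl}\beta=\int\nabla m:\nabla\beta$, and $v\cdot A^3=J\,h_t\circ Y_h$ on the boundary. This gives (5.1).

**The equation (6.3).** Test (1.1) with $\nabla\chi$, and write

$$
D_tu=\nabla\big(\phi_t+\tfrac12|\nabla\phi|^2\big)+w\cdot\nabla\nabla\phi+D_tw.
$$

The gradient term and gravity give the left side of (6.3), because $h_t=G(h)\psi$. Since $w$ is orthogonal to gradients at every time,

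$$
\int D_tw\cdot\nabla\chi=-\int\nabla^2\chi(w,u)=-\int\nabla^2\chi(w,w)+\int\nabla^2\phi(w,\nabla\chi).
$$

The viscous term is $2\nu\int\nabla u:\nabla^2\chi=2\nu\int_{\Sigma_t}u\cdot\partial_{\mathbf n}\nabla\chi$.

**Lamb's modes.** Let $k=|\xi|\le2\nu^{-1/4}$ and $\varkappa=\sqrt{k^2+\mu/\nu}$. Then $\operatorname{Re}\varkappa\approx|\varkappa|\approx\nu^{-1/2}k^{1/4}$. Define

$$
\mathsf M(\xi,z)=2\nu\big[e^{kz}(ik\xi,k^2)-e^{\varkappa z}(i\varkappa\xi,k^2)\big].
$$

Consider $(h,\psi,m)=(1,\mu/k,\mathsf M)e^{\mu t+i\xi\cdot y}$, with pressure $-\mu k^{-1}(\mu+2\nu k^2)e^{kz}h$. Substitution shows that it satisfies the Stokes equations, the kinematic condition and the tangential stress condition. The normal stress condition is (1.3). Also $\|\mathsf M\|_{L^2_z}\lesssim\nu^{3/4}k^{9/8}$.

Taking real parts, we define

$$
\mathbb Lg=\big(g+i\operatorname{Re}\Lambda^{-1/2}d(\Lambda)g,\ \operatorname{Re}\mathsf M(-i\nabla_y,z)g\big).
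$$

Then $\mathfrak F(\mathbb Lg,\mathbf X')=\langle\mathbb L(\partial_t-\mu(\Lambda))g,\mathbf X'\rangle$, as used in Lemma 6.2.

## Appendix B. Local Solutions for Fixed Viscosity

A solution is *strong* if, in the Lagrangian coordinates of the fluid, $u,\partial_tu,\nabla^2u,\nabla\pi\in L^{5/2}_{\rm loc}(dt;L^2\cap L^4)$. Let $\mathsf Z=(\partial_1,\partial_2,\frac z{1-z}\partial_z)$.

**Lemma B.1.** *Let $h_0\in H^\infty$, with $|\nabla h_0|_{W^{2,\infty}}$ small. Let $u_0$ be divergence free and compatible, with $\mathsf Z^\alpha u_0^\flat\in H^2$ for all $\alpha$. Then (1.1) has a unique strong solution on an interval whose length depends only on $\nu$ and $|h_0|_{H^4}+\|u_0^\flat\|_{H^2}$. On this interval $h\in C_tH^\infty$, and $\mathsf Z^\alpha(u^\flat,\partial_tu^\flat,\nabla^2u^\flat,\nabla\pi^\flat)\in L^2_tL^2$ for all $\alpha$.*

*Proof.* We use the maximal regularity theorem of [ShS] for the half-space problem

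$$
\partial_tv-\operatorname{div}(2\nu Sv-\pi I)=f,\qquad \operatorname{div}v=\operatorname{div}R,\qquad (2\nu Sv-\pi I)e_3|_{z=0}=g.
$$

For $1<s,s'<\infty$ and data vanishing before the initial time, it has a unique solution, and on bounded time intervals

$$
\|(v,\partial_tv,\nabla^2v,\nabla\pi)\|_{L^{s'}L^s}\le C_\nu\big(\|(f,\partial_tR,\nabla\operatorname{div}R,\nabla g)\|_{L^{s'}L^s}+\|(\operatorname{div}R,g)\|_{H^{1/2,s'}L^s}\big).
$$

Take $s'=5/2$ and $s=2,4$. The space $H^2$ embeds in the corresponding trace spaces $B^{6/5}_{s,5/2}$.

In the Lagrangian coordinates $X=X_0+\int v$, with $X_0=(y,z+h_0)$, system (1.1) is a small perturbation of this problem for short times. Gravity is a boundary term of lower order. Existence and uniqueness follow by the usual contraction argument, as in [Sh]. The contraction is analytic in its arguments, so the solution depends smoothly on the parameter in any smooth family of compatible data $(X_0,v_0)$.

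For the regularity we use the relabelling argument of [EM]. Let $\Psi_\theta$, $\theta\in\mathbb R^3$, be the joint flow of the commuting fields $\mathsf Z$. The data $(X_0,v_0)\circ\Psi_\theta$ depend smoothly on $\theta$. By uniqueness they generate the solution $(X,v,\pi)\circ\Psi_\theta$. Differentiating at $\theta=0$ shows that all conormal derivatives lie in the solution space, on the same time interval.

In particular the surface is smooth. The change to the coordinates $(y,z+h)$ preserves the boundary and has the same conormal regularity, so it preserves these spaces. ∎

The hypotheses of the lemma hold again at almost every later time. So the solution continues as long as the slope stays small and $|h|_{H^4}+\|u^\flat\|_{H^2}$ stays bounded.
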